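\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\sL}{\mathscr L}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Nm}{\mathbf N}
\newcommand{\tF}{\widetilde F}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Gal}{Gal}
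\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Square classes of orthogonal Artin twists]{The square classes of central $L$-values for $\GL_{2n}$ twisted by orthogonal Artin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal representation of symplectic type of $\GL_{2n}$ over a totally real field, and let $\rho$ be an orthogonal Artin representation. We prove that $L(\frac12,\Pi\otimes\rho)/L(\frac12,\Pi)^{\dim\rho}$ is, up to an explicit conductor factor, a square in the coefficient field of $\Pi$ and $\rho$. We assume that the archimedean places and the ramified places of $\Pi$ split in the field cut out by $\rho$, that the relevant base changes of $\Pi$ exist, and that the central value over this field is non-zero. The rank $n$ and the Galois group are arbitrary, and the base changes exist for all odd symmetric powers of non-CM newforms with trivial character. The result extends a theorem of Waldspurger on quadratic twists for $\GL_2$. It is a number field counterpart, for Artin twists, of the theorem of Abdurrahman and Venkatesh on symplectic central values over function fields.
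\end{abstract}

\maketitle

\section{Introduction}

The central value of a symplectic motivic $L$-function is expected to be a square, once a period and some local factors have been removed. For elliptic curves this expectation comes from the Birch and Swinnerton-Dyer formula and the Cassels--Tate pairing, and in general it comes from the Bloch--Kato conjecture and the pairing of Flach (\cite{Fl}). The basic analytic result in this direction is due to Waldspurger (\cite{Wa}). If two quadratic twists of a cohomological cusp form on $\mathrm{PGL}_2$ agree at the bad places, then the ratio of their central values is an explicit factor times a square in the field of rationality.

In higher degree, statements of this kind were obtained for triple products by Harris and Kudla (\cite{HK}), and Dummigan and Watkins found numerical evidence for odd symmetric powers of elliptic curves (\cite{DW}). Twists of elliptic curves by Artin representations $\rho$ were studied by Dokchitser, Evans and Wiersema in \cite{DEW}. They deduce from standard conjectures that the normalized central value lies in $\Q(\rho)$ and is positive if $\rho$ is orthogonal. They also show by example that the usual arithmetic invariants do not determine such values, which can differ by units.

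Over function fields, Abdurrahman and Venkatesh (\cite{AV}) proved, under some hypotheses, that the square class of the central value of an unramified symplectic local system $V$ is given by a second \'etale Chern class. They pose the problem of extending this to number fields and to ramified representations (\cite[\S1.3]{AV}). If $\rho$ is special orthogonal then $c_2(V\otimes\rho)\equiv\dim\rho\cdot c_2(V)\pmod 2$. Their formula therefore predicts that the central value of $V\otimes\rho$ should have the square class of the $(\dim\rho)$-th power of the central value of $V$, up to local terms.

In this paper we prove this prediction over totally real fields, in every rank and with explicit local terms, under the three conditions listed below. The statement is parallel to the theorem of Fr\"ohlich and Queyrut on orthogonal root numbers (\cite{FQ}), and it too is reduced to dihedral representations by induction. Here, however, the reduction enlarges the field of coefficients, and a separate argument is needed to descend the square root.

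We now state the results. Let $F$ be a totally real field with adele ring $\A$. Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_{2n}(\A)$ of \emph{symplectic type}, which means that its exterior square $L$-function has a pole at $s=1$. Then $\Pi$ is self-dual with trivial central character, and its field of rationality $E=\Q(\Pi)$ is a real number field. At an embedding $\iota:F\hookrightarrow\R$ its weight has the form
\[ \mu_\iota=(\mu_{\iota,1},\dots,\mu_{\iota,n},-\mu_{\iota,n},\dots,-\mu_{\iota,1}),\qquad \mu_{\iota,1}\geq\dots\geq\mu_{\iota,n}\geq0. \]
Put $|\mu_\iota|:=\mu_{\iota,1}+\dots+\mu_{\iota,n}$ and, for $\delta\in F^\times$, put $\delta^\mu:=\prod_\iota\iota(\delta)^{|\mu_\iota|}\in E^\times$. Fix a finite set $S$ of places containing the archimedean ones and those at which $\Pi$ ramifies. Let $\tF/F$ be a finite Galois extension such that
\begin{itemize}
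\item[(H1)] every place in $S$ splits completely in $\tF$;
\item[(H2)] for every intermediate field $M$ with $\Gal(\tF/M)$ solvable there is a cuspidal representation $\Pi_M$ of symplectic type of $\GL_{2n}(\A_M)$ whose local parameters are the restrictions of those of $\Pi$;
\item[(H3)] $L(\half,\Pi_{\tF})\neq0$.
\end{itemize}
For a representation $\rho$ of $\Gal(\tF/F)$, let $\ff(\rho)$ be its Artin conductor and let $E(\rho)$ be the field generated over $E$ by its character. We call $\rho$ \emph{orthogonal} if it can be realized over $\R$. In that case we choose $\delta_\rho\in F^\times$ such that $\det\rho$ cuts out $F(\sqrt{\delta_\rho})$. We write $\Nm$ for the absolute norm.

Our main theorem, proved in \S\ref{sec-proof}, reads as follows.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)} and let $\rho$ be an orthogonal representation of $\Gal(\tF/F)$. Then $L(s,\Pi\otimes\rho)$ is holomorphic and non-zero at $s=\frac12$, and
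\[ \sL(\rho):=\Nm\ff(\rho)^{n^2/2}\,\delta_\rho^{\,\mu}\;\frac{L(\half,\Pi\otimes\rho)}{L(\half,\Pi)^{\dim\rho}} \]
is the square of an element of $E(\rho)^\times$.
\end{theorem}

Condition (H2) is known for symmetric powers of modular forms (\cite{NT}, \cite{CNT}), so we obtain

\begin{corollary}\label{coro}
Let $f$ be a non-CM newform of even weight $k$ and trivial character, and let $\Pi=\Sym^{2n-1}f$. Let $\tF/\Q$ be a totally real finite Galois extension in which the primes dividing the level of $f$ split completely, and suppose that $L(\half,\Pi_{\tF})\neq0$. Then
\[ \ff(\rho)^{(k-1)n^2/2}\;\frac{L(\half,\Pi\otimes\rho)}{L(\half,\Pi)^{\dim\rho}}\in\bigl(\Q(f,\rho)^\times\bigr)^2 \]
for every orthogonal representation $\rho$ of $\Gal(\tF/\Q)$.
\end{corollary}

The proof rests on two results about dihedral twists, for which we only assume that $L(\half,\Pi)\neq0$. Let $K/F$ be a quadratic extension split at $S$. Let $\chi$ be a finite order character of $\A_K^\times/K^\times\A^\times$ that is trivial above $S$, and put $\tau=\Ind_K^F\chi$. In Section \ref{sec-periods} we attach to these data a period $P_\kappa$ over $\GL_n(K)\subset\GL_{2n}(F)$, of the kind considered by Guo and Jacquet (\cite{Guo}). We compare it with the period $P_0$ of Friedberg and Jacquet over $\GL_n\times\GL_n$ (\cite{FJ}). Both are linear forms on the vectors of $\Pi$ that are spherical outside $S$. The first result corresponds to Theorem \ref{thm-comparison}.

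\begin{theorem}\label{intro-comparison}
We have $P_\kappa=y\cdot P_0$ for a scalar $y$ satisfying
\[ y^2=\Nm\ff(\tau)^{n^2/2}\;\frac{L(\half,\Pi\otimes\tau)}{L(\half,\Pi)^2}. \]
\end{theorem}

For $n=1$ this is a form of Waldspurger's formula, which Popa made explicit for real quadratic fields (\cite{Po}). For general $n$ the closest earlier result is the non-vanishing criterion of Matringe, Offen and Yang for trivial $\chi$ (\cite{MOY}; see also \cite{PWZ}, \cite{XZ}). We follow their use of a Maass--Selberg relation on $\GL_{4n}$, a technique going back to \cite{JLR}. To obtain an exact formula we evaluate a local intertwining period for arbitrary ramification of $K$ and $\chi$, using test vectors modelled on those of Gross and Prasad (\cite{GP}). The unramified case is due to Suzuki and Xue (\cite{SX}). No computation is needed at $S$, because the contribution of these places is the same for the two periods.

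The second result corresponds to Theorem \ref{thm-dihedral}.

\begin{theorem}\label{intro-dihedral}
The number $\sL(\tau)$ has a square root $z(\chi)\in E(\tau)$ such that $\sigma(z(\chi))=z(\sigma\circ\chi)$ for all $\sigma\in\Aut(\C/E)$.
\end{theorem}

These results lead to Theorem \ref{main} in three steps.
\begin{enumerate}
\item Since $K$ is totally real, $P_\kappa$ and $P_0$ are integrals over cycles of the same dimension in the same locally symmetric space. The non-vanishing theorem of Sun (\cite{Sun}) then turns Theorem \ref{intro-comparison} into Theorem \ref{intro-dihedral}.
\item The square root depends on the choice of a place of $K$ above each place in $S$. This dependence is governed by local signs whose product is $1$, and it follows that $z(\chi)$ is invariant under conjugation of $\chi$ in suitable abelian towers (Proposition \ref{prop-descent}).
\item Induction theorems reduce Theorem \ref{main} to dihedral twists over larger fields, and step (2) shows that the square roots so obtained lie in $E(\rho)$.
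\end{enumerate}

\begin{remark}
Theorem \ref{main} compares twists of $\Pi$ with $\Pi$ itself. It does not determine the square class of $L(\half,\Pi)$ with respect to a motivic period, and that part of the problem of Abdurrahman and Venkatesh is not addressed here. As for (H3), note that under (H1) every self-dual twist $\Pi\otimes\rho$ has root number $\varepsilon(\half,\Pi)^{\dim\rho}$. Hence no zero is forced when $\varepsilon(\half,\Pi)=1$.
\end{remark}

\section{Twisted linear periods}\label{sec-periods}

\subsection{Conventions}

Let $F$, $\Pi$, $S$ be as in the introduction and put $N:=2n$. In Sections \ref{sec-periods}--\ref{sec-values} we assume that
\[ L(\half,\Pi)\neq0. \]
From now on the Euler factors at $S$ are removed from all $L$-functions. This does not change the ratios above, since our Artin representations are trivial at $S$ and the local factors of $\Pi$ are finite at $s=\frac12$. Put $F_S:=\prod_{v\in S}F_v$. Let $\Pi^\circ$ be the space of smooth vectors of $\Pi$ fixed by $\GL_N(\cO_v)$ for all $v\notin S$.

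Let $V$ be an $F$-vector space of dimension $r$ and let $g:\A^r\to V\otimes\A$ be an isomorphism. For a function $\varphi$ on $\GL_r(F)\backslash\GL_r(\A)$ we write $\varphi(g):=\varphi(\gamma g)$, where $\gamma:V\to F^r$ is any $F$-linear isomorphism.

We normalize Haar measures on $\GL_r(F_v)$ and $F_v$, for $v$ finite, by giving volume $1$ to the integral points. On $\GL_r(\R)$ and $\R$ we fix Haar measures and use them at all real places.

\subsection{Quadratic data}

\begin{definition}
A \emph{quadratic datum} is a triple $\kappa=(K,\chi,o)$ in which
\begin{itemize}
\item $K$ is a quadratic \'etale $F$-algebra;
\item $\chi$ is a finite order character of $\A_K^\times/K^\times\A^\times$ that is trivial on $(K\otimes F_S)^\times$;
\item $o$ is an isomorphism of $F_S$-algebras $K\otimes F_S\simeq F_S\times F_S$, called the \emph{orientation}.
\end{itemize}
The \emph{split datum} is $\kappa_0:=(F\times F,1,\mathrm{id})$.
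\end{definition}

We write $x\mapsto\bar x$ for the involution of $K$ and $\tau_\kappa$ for the two-dimensional orthogonal representation induced from $\chi$. Thus $L(s,\Pi\otimes\tau_{\kappa_0})=L(s,\Pi)^2$. For $v\notin S$ the orders of $K_v$ are the rings $\cO_v+\varpi_v^c\cO_{K_v}$ with $c\geq0$. Let $R_v$ be the largest of them on whose units $\chi$ is trivial. Let $\fd=\fd_\kappa$ be the product of the discriminants of the $R_v$.

\begin{lemma}\label{lem-orders}
\begin{enumerate}
\item We have $\fd=\ff(\tau_\kappa)$.
\item If an $R_v$-lattice $\Lambda\subset K_v^r$ is not free, then there is $a\in\GL_r(K_v)$ with $a\Lambda=\Lambda$ and $\chi(\det a)\neq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $K_v/F_v$ is ramified. The graded pieces of even index of the unit filtration of $K_v$ are generated by units of $F_v$, so the conductor exponent of $\chi_v$ is even. In all cases, therefore, $\chi_v$ has conductor $\varpi_v^c\cO_{K_v}$, where $R_v=\cO_v+\varpi_v^c\cO_{K_v}$. Part (1) now follows from the formula for the conductor of an induced character.

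A lattice over a local quadratic order is a direct sum of lattices of rank one, and each of these is free over its ring of multipliers (\cite[\S7]{Ba}). If $\Lambda$ is not free, one of these rings $R'$ is strictly larger than $R_v$. Take $a$ to act on the corresponding summand by a unit of $R'$ on which $\chi\neq1$, and trivially on the others.
\end{proof}

\subsection{The periods}

For $r\geq1$ let $H_r$ denote $\GL_r(K)$, viewed as an algebraic group over $F$. Its determinant $\det$ takes values in $K^\times$. We give $\GL_r(R_v)$ volume $1$ for $v\notin S$, and we give $H_r(F_S)=\GL_r(F_S)^2$ the product measure. Choose an isomorphism
\[ g_r:\A^{2r}\longrightarrow K^r\otimes\A \]
that takes $\cO_v^{2r}$ onto $R_v^r$ for $v\notin S$, and whose $S$-component is the identification $F_S^r\oplus F_S^r=K^r\otimes F_S$ given by $o$. Put $[H_r]:=\A^\times H_r(F)\backslash H_r(\A)$ and define
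\[ P_\kappa(\varphi):=\int_{[H_n]}\varphi(hg_n)\chi(\det h)\,dh\qquad(\varphi\in\Pi^\circ). \]
This integral converges absolutely and is continuous in $\varphi$ (\cite{AGR}). It does not depend on the choice of $g_n$. Write $P_0:=P_{\kappa_0}$. By \cite{FJ}, $P_0$ is the product of $L(\half,\Pi)$ and a non-zero linear form on $\Pi^\circ$. Hence $P_0\neq0$.

\subsection{Local signs}

Let $v\in S$. The space of continuous linear forms on $\Pi_v$ that are invariant under $\GL_n(F_v)\times\GL_n(F_v)$ has dimension at most one (\cite{JR}, \cite{AiG}). Since $P_0\neq0$, it is a line. The element $w=\bigl(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\bigr)$ acts on this line by a sign $\epsilon_v$, which depends only on $\Pi_v$. Writing $w_v$ for $w$ placed at $v$, we have
\begin{equation}\label{eq-sign}
P_0(w_v\varphi)=\epsilon_vP_0(\varphi)\qquad(\varphi\in\Pi^\circ).
\end{equation}

\begin{lemma}\label{lem-signs}
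$\prod_{v\in S}\epsilon_v=1$.
\end{lemma}

\begin{proof}
The element $w\in\GL_N(F)$ normalizes $\GL_n\times\GL_n$ and preserves its measure, so $P_0(w\varphi)=P_0(\varphi)$. For $v\notin S$ the element $w_v$ fixes $\varphi$. Now apply \eqref{eq-sign}.
\end{proof}

\section{A comparison formula for periods}

The goal of this section is Theorem \ref{thm-comparison}. We integrate a truncated Eisenstein series on $\GL_{2N}$ over $[H_N]$. The closed orbit produces $P_\kappa\otimes P_\kappa$, and the open orbit produces $L(s+\half,\Pi\otimes\tau_\kappa)$.

Let $P\subset\GL_{2N}$ be the stabilizer of $F^N\oplus0$, and let $\mathcal C=\prod_v\mathcal C_v$ be the standard maximal compact subgroup of $\GL_{2N}(\A)$. For $g=u\diag(m_1,m_2)k$, with $u$ in the unipotent radical of $P$ and $k\in\mathcal C$, put $\hgt(g):=|\det m_1/\det m_2|$. We use the same notation locally.

\subsection{A local integral}

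Fix $v\notin S$. In this subsection only, $F,K,\cO,R,\chi$ denote the local objects at $v$, and $q$ is the cardinality of the residue field. Write $R=\cO[\theta]$. Embed $\GL_N(K)$ in $\GL_{2N}(F)$ by means of the basis
\begin{equation}\label{eq-basis}
e_1,\dots,e_N,\theta e_1,\dots,\theta e_N.
\end{equation}
Let $f^\circ_s$ be the spherical vector of the normalized induction of $\Pi_v|\det|^s\otimes\Pi_v|\det|^{-s}$ from $P$. Let $\langle\,\cdot\,\rangle:\Pi_v\otimes\Pi_v\to\C$ be the invariant pairing with $\langle f_s^\circ(1)\rangle=1$. Define
\[ J_v(s):=\int_{\GL_N(F)\backslash\GL_N(K)}\langle f_s^\circ(h)\rangle\chi(\det h)\,dh. \]

\begin{proposition}\label{prop-local}
We have $\hgt(h)\leq1$ for all $h\in\GL_N(K)$. For $\mathrm{Re}(s)$ large, $J_v(s)$ converges absolutely and
\[ J_v(s)=L_v(s+\half,\Pi\otimes\tau_\kappa)\,\frac{L_v(2s,\Pi,\wedge^2)}{L_v(2s+1,\Pi,\Sym^2)}. \]
\end{proposition}

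\begin{proof}
Let $\Lambda=hR^N$. Put $\Lambda':=\Lambda\cap F^N$, and let $\Lambda''$ be the image of $\Lambda$ under $a+b\theta\mapsto b$. Then $\Lambda'\subset\Lambda''$ and $\hgt(h)=[\Lambda'':\Lambda']^{-1}\leq1$. After a translation by $\GL_N(F)$ we may assume that $\Lambda'=\cO^N$. In that case $\Lambda\supset R^N$ and $\hgt(h)=[\Lambda:R^N]^{-1}$. The number of such lattices of given index, and the value of any zonal spherical function at the relative position of $\Lambda'$ and $\Lambda''$, are bounded by a power of the index. This gives the absolute convergence of $J_v(s)$ and of the integrals below.

Let $q^{-\nu_1},\dots,q^{-\nu_N}$ be the Satake parameters of $\Pi_v$ and put $x_i:=q^{-\nu_i-s}$. Consider the character of the diagonal torus of $\GL_{2N}(F)$ equal to $|\cdot|^{\nu_i+s}$ on the line of $e_i$ and to $|\cdot|^{-\nu_i-s}$ on the line of $\theta e_i$. Let $\Phi$ be the normalized spherical vector of its induction from the Borel subgroup defined by the ordering \eqref{eq-basis}. Let $\Phi'$ be the analogous vector for the ordering $e_1,\theta e_1,\dots,e_N,\theta e_N$. Denote the unipotent radicals of these two Borel subgroups by $\mathbf U$ and $\mathbf U'$. Since $\Pi_v$ is self-dual,
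\[ \langle f_s^\circ(h)\rangle=\int_{\GL_N(\cO)}\Phi(kh)\,dk. \]
Let $B=DU$ be the upper triangular Borel subgroup of $\GL_N$, and let $\delta_K$ be the modulus character of $B(K)$. Give volume $1$ to all groups of $\cO$-points and of $R$-points. Integration in stages gives $J_v(s)=\int_{B(K)\backslash\GL_N(K)}\Psi(h)\,dh$, where
\[ \Psi(h):=\int_{D(F)\backslash D(K)}\delta_K(t)^{-1}\chi(\det th)\int_{U(F)\backslash U(K)}\Phi(uth)\,du\,dt. \]

The natural map $U(F)\backslash U(K)\to(\mathbf U\cap\mathbf U')\backslash\mathbf U'$ is a measure-preserving bijection. Indeed, write the elements of $\mathbf U'$ in $2\times2$ blocks. The diagonal blocks lie in $\mathbf U$. On the block $(i,j)$ with $i<j$ the map is
\[ K/F\longrightarrow\End_F(K)\big/\{A:A(1)\in F\}, \]
which is bijective and takes $R/\cO$ onto the image of $\End_\cO(R)$. The assertion follows by filtering by $j-i$. The inner integral is thus a standard intertwining integral. The two orderings differ on the pairs $(e_j,\theta e_i)$ with $i<j$, so the Gindikin--Karpelevich formula gives
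\begin{equation}\label{eq-GK}
\int_{U(F)\backslash U(K)}\Phi(uth)\,du=\prod_{i<j}\frac{1-q^{-1}x_ix_j}{1-x_ix_j}\cdot\Phi'(th).
\end{equation}

Let $\Lambda_1,\dots,\Lambda_N\subset K$ be the graded pieces of $\Lambda=hR^N$ for the standard flag of $K^N$. Then $\Phi'(th)$ depends only on the lattices $t_i\Lambda_i$. If some $\Lambda_i$ is not free, Lemma \ref{lem-orders} with $r=1$ shows that $\Psi(h)=0$. If all the $\Lambda_i$ are free, then $h\in B(K)\GL_N(R)$. With our measures it follows that $J_v(s)=\Psi(1)$.

On $D(K)$, the character $\delta_K$ is the square root of the modulus character of the parabolic subgroup of $\GL_{2N}(F)$ of type $(2,\dots,2)$. Hence $\Psi(1)$ is the product of the constant in \eqref{eq-GK} and of the rank one integrals
\[ j_i=\sum_{\Lambda=tR,\ \Lambda\cap F=\cO}\chi(t)\,[\Lambda:R]^{-s_i},\qquad s_i:=\nu_i+s+\half, \]
the sum being over lattices. The inverses $t^{-1}R$ are exactly the principal ideals of finite index of $R$ that are not contained in $\varpi R$. Since $\chi(\varpi)=1$, we get
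\[ j_i=(1-q^{-2s_i})\int_{R\cap K^\times}\chi^{-1}(t)|t|_K^{s_i}\,d^\times t. \]
If $R$ is maximal, the last integral is $L(s_i,\chi^{-1})=L(s_i,\chi)$. Otherwise $R$ is the disjoint union of $R^\times$ and $\varpi R'$, where $R'$ is the next larger order. As $\chi$ is non-trivial on $R'^\times$, the set $\varpi R'$ contributes $0$, and the integral is $1=L(s_i,\chi)$. In both cases $j_i=(1-q^{-1}x_i^2)L(s_i,\chi)$. Multiplying these factors by the constant in \eqref{eq-GK} gives the formula.
\end{proof}

\subsection{Eisenstein series}

Let $\mathcal A$ be the space of $\mathcal C$-finite functions $f:\mathcal C\to\Pi\otimes\Pi$ that are left equivariant under $P(\A)\cap\mathcal C$ and right invariant under $\mathcal C_v$ for all $v\notin S$. For $f\in\mathcal A$ and $g=u\diag(m_1,m_2)k$ put
\[ f_s(g):=\hgt(g)^{s+n}f(k)(m_1,m_2),\qquad \mathcal E(g,f,s):=\sum_{\gamma\in P(F)\backslash\GL_{2N}(F)}f_s(\gamma g). \]
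We use the following standard facts (\cite{MW}, \cite{Ar}). The only non-zero proper constant term of $\mathcal E$ is the one along $P$, and it equals $f_s+(M(s)f)_{-s}$ for an operator $M(s)$ on $\mathcal A$. Both $\mathcal E$ and $M(s)$ are meromorphic in $s$ and holomorphic at $s=0$. Moreover,
\begin{equation}\label{eq-M0}
M(0)=-1
\end{equation}
by \cite[Proposition 6.3]{KS}. For $T$ large, Arthur's truncation $\Lambda^T\mathcal E$ is rapidly decreasing, locally uniformly in $s$ away from the poles of $\mathcal E$. For $\mathrm{Re}(s)$ large,
\begin{equation}\label{eq-trunc}
\Lambda^T\mathcal E(g,f,s)=\sum_{\gamma}\Xi(\gamma g),\qquad\Xi:=\mathbf 1_{\hgt\leq T}\,f_s-\mathbf 1_{\hgt>T}\,(M(s)f)_{-s}.
\end{equation}

We also need to bound this series absolutely. Let $\|g\|_P$ be the infimum of a fixed norm on the orbit of $g$ under $P(F)$, the centre and the adelic unipotent radical of $P$. Let $\|g\|_G$ be the infimum on the orbit under $\GL_{2N}(F)$ and the centre. Cusp forms decrease rapidly, so for any $A$ we have $|\Xi(g)|\ll\|g\|_P^{-A}$ once $\mathrm{Re}(s)$ is large enough. Furthermore, $\|g\|_G$ is bounded by a fixed power of $\|\gamma g\|_P$, and $\sum_\gamma\|\gamma g\|_P^{-A_0}$ has moderate growth for some $A_0$. Hence $\sum_\gamma|\Xi(\gamma g)|$ is bounded by any prescribed negative power of $\|g\|_G$ when $\mathrm{Re}(s)$ is large. By \cite{AGR}, the series \eqref{eq-trunc} can then be integrated over $[H_N]$ term by term.

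\subsection{Unfolding}

We may choose $g_N=(g_n\oplus g_n)w_0$, where $w_0\in\mathcal C$ is trivial outside $S$ and, at $S$, interchanges the second and third of four blocks of size $n$. Let $\mathcal C'$ be the standard maximal compact subgroup of $\GL_N(F_S)^2\subset\GL_{2N}(F_S)$, and put
\[ I_\kappa(f):=\int_{\mathcal C'}(P_\kappa\otimes P_\kappa)\bigl(f(w_0k)\bigr)\,dk. \]

\begin{proposition}\label{prop-unfold}
There are a constant $c>0$ and a function $J(f,s)$, both independent of $\kappa$, such that for $T$ and $\mathrm{Re}(s)$ large
\begin{multline*}
\int_{[H_N]}\Lambda^T\mathcal E(hg_N,f,s)\chi(\det h)\,dh=\Nm\fd^{\,n(s+n)}L(s+\half,\Pi\otimes\tau_\kappa)J(f,s)\\
+c\,\Nm\fd^{\,n^2/2}\;\frac{T^sI_\kappa(f)-T^{-s}I_\kappa(M(s)f)}{s}.
\end{multline*}
\end{proposition}

\begin{proof}
The terms of \eqref{eq-trunc} are indexed by the $F$-subspaces $Y$ of dimension $N$ of $W:=K^N$. The term of $Y$ is $\Xi(\gamma hg_N)$, for any isomorphism $\gamma:W\to F^{2N}$ taking $Y$ to $F^N\oplus0$. We group these terms into orbits under $H_N(F)$. Write $K=F[\theta]$, and let $Y_0:=\{a\in Y:\theta a\in Y\}$ be the largest $K$-submodule of $Y$. There are four cases.

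\smallskip
(a) \emph{$0\neq Y_0\neq Y$.} The map $(Y/Y_0)\otimes_FK\to W/Y_0$ is injective and $K$ is semisimple. Hence the restriction map $\Hom_K(W/Y_0,Y_0)\to\Hom_F(Y/Y_0,Y_0)$ is surjective. The unipotent group $1+\Hom_K(W/Y_0,Y_0)$ is normal in the stabilizer of $Y$ and acts trivially on $W/Y$. By what we have just seen, it maps onto the unipotent radical of a proper parabolic subgroup of $\GL(Y)$. The orbit contributes $0$ because $\Pi$ is cuspidal.

\smallskip
(b) \emph{$Y_0=Y$ and $Y$ is not free over $K$.} Then $K$ is split and $Y=F^a\oplus F^b$ with $a\neq b$. The contribution of the orbit factors through an integral of a cusp form on $\GL_N$ over $\SL_a\times\SL_b$. Such integrals vanish (\cite{AGR}; see also \cite[Proposition 2.1]{FJ}).

\smallskip
(c) \emph{$Y_0=Y$ and $Y$ is free over $K$.} These subspaces form the orbit of $K^n\oplus0$, whose stabilizer is $Q=(H_n\times H_n)\ltimes\M_n(K)$. Give $R_v$ volume $1$ for $v\notin S$. The volume of $K\backslash\A_K$ is then $\Nm\fd^{1/2}$ times a constant depending only on $F$. So the unipotent radical of $Q$ contributes a fixed multiple of $\Nm\fd^{\,n^2/2}$.

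The modulus character of $Q$ cancels the factor $\hgt^n$ in $f_s$. Integration over $F^\times\backslash\A^\times$, embedded centrally in the first factor $H_n$, turns $\mathbf 1_{\hgt\leq T}\hgt^s$ and $\mathbf 1_{\hgt>T}\hgt^{-s}$ into the same fixed multiple of $T^s/s$ and $T^{-s}/s$. What remains is an integral over $h\in Q(\A)\backslash H_N(\A)$ of products of two $\chi$-periods over $[H_n]$.

Let $v\notin S$ and $\Lambda=h_vR_v^N$. The two cusp forms are invariant under the stabilizers of the lattices $\Lambda\cap K_v^n$ and $\Lambda/(\Lambda\cap K_v^n)$, respectively. By Lemma \ref{lem-orders}, the product of the periods vanishes unless both lattices are free, that is, unless $h_v\in Q(F_v)\GL_N(R_v)$. With our measures, the integral at $v$ thus reduces to evaluation at $h_v=1$. The integral at $S$ is a fixed multiple of the integral over $\mathcal C'$. This orbit therefore gives the second term of the formula.

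\smallskip
(d) \emph{$Y_0=0$.} These subspaces form the orbit of $F^N\subset K^N$, whose stabilizer is $\GL_N(F)$. Take $\gamma=\gamma_\theta$, where $\gamma_\theta(a+b\theta):=(a,b)$. For $v\notin S$ let $\theta_v$ be a generator of $R_v$ over $\cO_v$, and for $v\in S$ let $\theta_v:=o^{-1}(1,0)$. Write $\theta=a_v+b_v\theta_v$. Then $\gamma_\theta=p_v\gamma_{\theta_v}$ for an element $p_v\in P(F_v)$ with Levi component $\diag(1_N,b_v^{-1}1_N)$. The product formula applied to $(\theta-\bar\theta)^2=b_v^2(\theta_v-\bar\theta_v)^2$ gives $\prod_v|b_v|_v=\Nm\fd^{1/2}$. As $\Pi$ has trivial central character, passing from the $\gamma_{\theta_v}$ to $\gamma_\theta$ multiplies $f_s$ by
\[ \prod_v|b_v|_v^{N(s+n)}=\Nm\fd^{\,n(s+n)}. \]

Next, $\hgt(\gamma_{\theta_v}h_vg_{N,v})\leq1$ for every $v$. For $v\notin S$ this is part of Proposition \ref{prop-local}. For $v\in S$ and $h_v=(h_1,h_2)$ the height equals $|\det h_1h_2|^{-1}\|h_v^{-1}\mathbf e\|^{-2}$, where $\mathbf e$ is the exterior product of the vectors $(e_i,e_i)$. The bound holds because $\det h_1^{-1}$ and $\det h_2^{-1}$ are two of the coordinates of $h_v^{-1}\mathbf e$. So, for $T$ large, $\Xi=f_s$ on the whole orbit.

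The integral over $\A^\times\GL_N(F)\backslash\GL_N(\A)$ is an invariant pairing on $\Pi\otimes\Pi$, and so it is a product of local pairings. The orbit therefore contributes
\[ \Nm\fd^{\,n(s+n)}J_S(f,s)\prod_{v\notin S}J_v(s). \]
Here $J_S(f,s)$ is an integral over $\GL_N(F_S)\backslash\GL_N(F_S)^2$ in which $\kappa$ does not appear. By Proposition \ref{prop-local}, this is the first term of the formula, with
\[ J(f,s):=J_S(f,s)\,L(2s,\Pi,\wedge^2)/L(2s+1,\Pi,\Sym^2).\qedhere \]
\end{proof}

\subsection{The comparison}

\begin{theorem}\label{thm-comparison}
For every quadratic datum $\kappa$ there is $y(\kappa)\in\C$ such that $P_\kappa=y(\kappa)P_0$, and
\[ y(\kappa)^2=\Nm\ff(\tau_\kappa)^{n^2/2}\;\frac{L(\half,\Pi\otimes\tau_\kappa)}{L(\half,\Pi)^2}. \]
\end{theorem}

\begin{proof}
The function $L(s,\Pi\otimes\tau_\kappa)$ is a Rankin--Selberg $L$-function for $\GL_N\times\GL_2$, so it is holomorphic at $s=\frac12$. Call $\ell$ the right hand side of the asserted formula.

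The left hand side in Proposition \ref{prop-unfold} is meromorphic in $s$ and holomorphic at $0$. Taking $\kappa=\kappa_0$ shows that $J(f,s)$ continues meromorphically, with at most a simple pole at $0$. For any $\kappa$, taking residues and using \eqref{eq-M0} gives
\[ \Nm\fd^{\,n^2/2}L(\half,\Pi\otimes\tau_\kappa)\Res_{s=0}J(f,s)=-2c\,I_\kappa(f). \]
Comparing with the case of $\kappa_0$ and using Lemma \ref{lem-orders}, we find that $I_\kappa=\ell\,I_{\kappa_0}$ on $\mathcal A$.

Put $\beta:=P_\kappa\otimes P_\kappa-\ell\,P_0\otimes P_0$. For every $f\in\mathcal A$, the continuous function $k\mapsto\beta(f(w_0k))$ on $\mathcal C'$ has integral zero. By the invariance of the periods, it factors through the compact image of $w_0\mathcal C'$ in $P(F_S)\backslash\GL_{2N}(F_S)$. The space $\mathcal A$ is stable under multiplication by $\mathcal C$-finite functions on this Grassmannian, and such functions are dense among the continuous ones. Hence $\beta(f(w_0))=0$.

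The values $f(w_0)$ are dense in $\Pi^\circ\otimes\Pi^\circ$, so $\beta=0$. In particular $P_\kappa(\varphi)^2=\ell\,P_0(\varphi)^2$ for all $\varphi$. Since $P_0\neq0$, the theorem follows.
\end{proof}

\begin{corollary}\label{coro-orientation}
Reversing the orientation at one place $v\in S$ multiplies $y(\kappa)$ by $\epsilon_v$. Moreover, $y(K,\chi^{-1},o)=y(K,\chi,o)$.
\end{corollary}

\begin{proof}
Reversing the orientation at $v$ replaces $g_n$ by $g_nw_v$, so the first claim follows from \eqref{eq-sign}. The involution of $K$ is an isomorphism from $(K,\chi,o)$ to the datum with character $\chi^{-1}$ and with the orientation reversed at every place of $S$. The second claim then follows from Lemma \ref{lem-signs}.
\end{proof}

\section{Special values of dihedral twists}\label{sec-values}

In this section we express $y(\kappa)$ as a ratio of two modular symbols. For the split datum these are the symbols of Ash and Ginzburg (\cite{AG}) and of Grobner and Raghuram (\cite{GR}).

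\subsection{Coefficient systems}\label{sec-coeff}

Let $V_\mu=\bigotimes_\iota V_{\mu_\iota}$ be the complex algebraic representation of highest weight $\mu$. It is self-dual, and $\GL_N(F)$ acts on $V_{\mu_\iota}$ through $\iota$.

We realize $V_{\mu_\iota}$ in the polynomial functions on $\M_N$, on which $\GL_N$ acts by conjugation. Let $\Delta_i$ be the lower left $i\times i$ minor and put $\mu_{\iota,n+1}:=0$. The polynomial $\prod_{i\leq n}\Delta_i^{\mu_{\iota,i}-\mu_{\iota,i+1}}$ is a highest weight vector of weight $\mu_\iota$, and it is homogeneous of degree $|\mu_\iota|$. It generates a copy of $V_{\mu_\iota}$ defined over $\Q$.

For $\Theta\in\M_N(F)$, let $\lambda_\Theta:V_\mu\to\C$ be the product of the evaluations at the matrices $\iota(\Theta)$. This linear form is invariant under the centralizer of $\Theta$. Put $\Theta_0:=\diag(1_n,-1_n)$. Then $\lambda_{\Theta_0}\neq0$, because $\Theta_0$ is conjugate to the antidiagonal permutation matrix, at which no $\Delta_i$ vanishes.

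Every $\sigma\in\Aut(\C/E)$ satisfies $\mu_{\sigma\iota}=\mu_\iota$ (\cite[Th\'eor\`eme 3.13]{Cl}). So $\sigma$ acts semilinearly on $V_\mu$, by conjugating the coefficients and moving the factor of index $\iota$ to the position $\sigma\iota$. This action commutes with $\GL_N(F)$, and
\begin{equation}\label{eq-lambda}
\lambda_\Theta\circ\sigma=\sigma\circ\lambda_\Theta\qquad\text{for all }\Theta\in\M_N(F).
\end{equation}

\subsection{Modular symbols}

Let $\mathcal U$ be a compact open subgroup of the finite adelic points of $\GL_N$, of the form $\mathcal U_S\times\prod_{v\notin S}\GL_N(\cO_v)$. Put $d:=[F:\Q]$ and $t:=d(n^2+n-1)$, and define
\[ X:=\A^\times\GL_N(F)\backslash\GL_N(\A)/\SO(N)^d\,\mathcal U,\qquad\mathcal H:=H^t_c(X,V_\mu). \]
Let $\mathcal H[\Pi]\subset\mathcal H$ be the subspace on which the Hecke operators outside $S$ act as on $\Pi^\circ$. It is stable under the semilinear action of $\Aut(\C/E)$.

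By a \emph{cocycle} we mean a $t$-cocycle of the relative Lie algebra complex of $\GL_N(\R)^d$, modulo the centre and $\SO(N)^d$, with values in $\Pi^{\mathcal U}\otimes V_\mu$. Let $\xi$ generate the top exterior power of the tangent space at the origin of $\bigl(\GL_n(\R)^2/\R^\times\SO(n)^2\bigr)^d$, a space of dimension $t$. For a cocycle $\omega$ put $\varphi_\omega:=\lambda_{\Theta_0}(\omega(\xi))\in\Pi^\circ$. We need the following known results.

\begin{theorem}\label{thm-known}
\begin{enumerate}
\item Every cocycle $\omega$ defines a rapidly decreasing closed form on $X$, hence a class $[\omega]\in\mathcal H$. These classes make up $\mathcal H[\Pi]$.
\item There are $\mathcal U_S$ and a cocycle $\omega$ such that $P_0(\varphi_\omega)\neq0$.
\end{enumerate}
\end{theorem}

Part (1) follows from the description of cohomology by automorphic forms and from strong multiplicity one; see \cite[\S3.5]{Cl} and \cite{FS}. Part (2) uses the assumption $L(\half,\Pi)\neq0$. It combines the cohomological interpretation of the Friedberg--Jacquet integral in \cite[\S6]{GR} with the archimedean non-vanishing theorem \cite[Theorem 5.1]{Sun}. The linear form on $V_\mu$ used there is a multiple of $\lambda_{\Theta_0}$, since the invariant linear forms make up a line. We fix $\mathcal U_S$ as in (2).

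Let $\kappa=(K,\chi,o)$ be a quadratic datum. Choose $\vartheta\in K^\times$ with $\bar\vartheta=-\vartheta$, taking $\vartheta=(1,-1)$ for $\kappa_0$. Write $o(\vartheta)=(\vartheta_\iota,-\vartheta_\iota)$ at the real place $\iota$, and define
\begin{equation}\label{eq-z}
z(\kappa):=y(\kappa)\prod_\iota\vartheta_\iota^{|\mu_\iota|}.
\end{equation}
Identify $K^n$ with $F^N$, and let $\Theta\in\M_N(F)$ be the matrix of multiplication by $\vartheta$. Let $X_\kappa$ be the quotient of $[H_n]$ by $\SO(n)^{2d}$ and by $\mathcal U_\kappa:=H_n(\A)\cap g_n\mathcal Ug_n^{-1}$. It is an orbifold of dimension $t$, oriented by $\xi$. The map $i:X_\kappa\to X$ induced by $h\mapsto hg_n$ is proper (\cite[Lemma 2.7]{As}), and $\chi\circ\det$ is locally constant on $X_\kappa$. So we may define
\[ \mathcal M_\kappa:\mathcal H\longrightarrow\C,\qquad\mathcal M_\kappa(\eta):=\int_{X_\kappa}\chi(\det h)\,\lambda_\Theta(i^*\eta). \]

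\begin{lemma}\label{lem-symbols}
$\mathcal M_\kappa=z(\kappa)\mathcal M_{\kappa_0}$ on $\mathcal H[\Pi]$, and $\mathcal M_{\kappa_0}$ is non-zero on $\mathcal H[\Pi]$.
\end{lemma}

\begin{proof}
At the real place $\iota$ we have $g_n^{-1}\Theta g_n=\vartheta_\iota\Theta_0$. By homogeneity, for $h\in H_n(\A)$,
\[ \lambda_\Theta\circ(hg_n)_\infty=\prod_\iota\vartheta_\iota^{|\mu_\iota|}\cdot\lambda_{\Theta_0}. \]
Therefore
\[ \mathcal M_\kappa([\omega])=r\prod_\iota\vartheta_\iota^{|\mu_\iota|}\cdot P_\kappa(\varphi_\omega), \]
where $r\neq0$ depends only on $\xi$, on the archimedean measures and on the volume of $\mathcal U_\kappa$. The components of $\mathcal U_\kappa$ outside $S$ are the groups $\GL_n(R_v)$, so $r$ is independent of $\kappa$. Now apply Theorems \ref{thm-comparison} and \ref{thm-known}.
\end{proof}

\subsection{Rationality of the square root}

For $\sigma\in\Aut(\C)$ put $\sigma\kappa:=(K,\sigma\circ\chi,o)$. We use the same $\vartheta$ for $\kappa$ and $\sigma\kappa$, and we take $\delta_{\tau_\kappa}=\vartheta^2$.

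\begin{theorem}\label{thm-dihedral}
We have $\sL(\tau_\kappa)=z(\kappa)^2$, and $\sigma(z(\kappa))=z(\sigma\kappa)$ for all $\sigma\in\Aut(\C/E)$. Moreover, $z(\kappa)\in E(\tau_\kappa)$.
\end{theorem}

\begin{proof}
The first equality follows from Theorem \ref{thm-comparison} and \eqref{eq-z}. The data $\kappa$ and $\sigma\kappa$ have the same orders $R_v$, so $X_{\sigma\kappa}=X_\kappa$. Integration of compactly supported classes over a component of $X_\kappa$ is defined over $\Q$. Together with \eqref{eq-lambda}, this gives $\sigma(\mathcal M_\kappa(\eta))=\mathcal M_{\sigma\kappa}(\sigma\eta)$, and likewise for $\kappa_0$. Lemma \ref{lem-symbols} then yields the second equality.

Finally, if $\sigma$ fixes $E(\tau_\kappa)$ then $\sigma\circ\chi=\chi^{\pm1}$. So $\sigma$ fixes $z(\kappa)$ by Corollary \ref{coro-orientation}.
\end{proof}

\subsection{Conjugation in abelian towers}

The field of values of a representation induced from $\tau_\kappa$ may be smaller than that of $\tau_\kappa$. This already happens for the four-dimensional representation of the Frobenius group of order $20$. The next result will allow us to descend $z(\kappa)$ accordingly.

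\begin{proposition}\label{prop-descent}
Suppose that $\Pi$ is the base change of a representation $\Pi_1$ over a subfield $F_1$ of $F$, that $S$ is the set of places above a set $S_1$, and that $(F_1,\Pi_1,S_1)$ also satisfies our standing assumptions. Let $(K,\chi,o)$ be a quadratic datum such that $K/F_1$ is an abelian field extension in which every place of $S_1$ splits completely. Then
\[ z(K,\chi\circ a^{-1},o)=z(K,\chi,o)\qquad\text{for all }a\in\Gal(K/F_1), \]
where both sides are formed with the same $\vartheta$.
\end{proposition}

\begin{proof}
By \eqref{eq-z}, it is enough to prove the equality for $y$. An orientation is the same thing as a choice of one place of $K$ above each place in $S$. By Corollary \ref{coro-orientation}, a change of orientation multiplies both sides by the same sign, so we are free to choose $o$. Let $\Sigma\subset\Gal(K/F_1)$ be a set of representatives modulo $\Gal(K/F)$. Fix a place $\tilde v$ of $K$ above each $v\in S_1$, and take $o=\{b\tilde v:b\in\Sigma,\ v\in S_1\}$.

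The automorphism $a$ preserves $F$ and $S$. By strong multiplicity one, the map $\varphi\mapsto\varphi\circ a^{-1}$ preserves $\Pi^\circ$. Moreover, $a$ carries $\kappa=(K,\chi,o)$ to $a\kappa:=(K,\chi\circ a^{-1},a(o))$, it fixes $\kappa_0$, and it respects our measures. By transport of structure, $P_{a\kappa}(\varphi\circ a^{-1})=P_\kappa(\varphi)$ and $P_0(\varphi\circ a^{-1})=P_0(\varphi)$. Hence $y(a\kappa)=y(\kappa)$.

Above each $v\in S_1$, the orientations $o$ and $a(o)$ differ at exactly $m:=\#(\Sigma\smallsetminus a\Sigma)$ places of $F$. This number does not depend on $v$. At all these places the local component of $\Pi$ is $\Pi_{1,v}$, so the local sign is the sign $\epsilon_v$ of $\Pi_1$. Corollary \ref{coro-orientation}, together with Lemma \ref{lem-signs} for $\Pi_1$, gives
\[ y(K,\chi\circ a^{-1},o)=\Bigl(\prod_{v\in S_1}\epsilon_v\Bigr)^{m}y(a\kappa)=y(\kappa).\qedhere \]
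\end{proof}

\section{Square classes of orthogonal Artin twists}

We now assume (H1)--(H3). For an intermediate field $M$ of $\tF/F$ put $\Gamma_M:=\Gal(\tF/M)$. All these fields are totally real, and over $M$ we work with the set of places above $S$. When $\Gamma_M$ is solvable, $\Pi_M$ is regular algebraic, its weight at $\iota$ is $\mu_{\iota|_F}$, and $\Q(\Pi_M)\subset E$. For any $M$ and any virtual character $\tau$ of $\Gamma_M$, the Euler product $L(s,\Pi_M\otimes\tau)$ is defined by restricting the parameters of $\Pi$. It satisfies the Artin formalism.

\subsection{Algebraicity}

\begin{lemma}\label{lem-nonzero}
Every $L(s,\Pi_M\otimes\tau)$ continues meromorphically, and it is holomorphic and non-zero at $s=\frac12$.
\end{lemma}

\begin{proof}
By Brauer's theorem we may assume that $\Gamma_M$ is solvable and that $\tau$ has degree one. Let $M'$ be the fixed field of the commutator subgroup of $\Gamma_M$. Then $L(s,\Pi_{M'})$ is the product of the entire functions $L(s,\Pi_M\otimes\psi)$, with $\psi$ of degree one. The claim follows from (H3) by induction on the order of $\Gamma_M$.
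\end{proof}

In particular, the results of Sections \ref{sec-periods}--\ref{sec-values} apply to $\Pi_M$ whenever $\Gamma_M$ is solvable. Let $W(\tau)$ be the Artin root number of $\tau$, and define
\[ x_M(\tau):=\bigl(W(\tau)\Nm\ff(\tau)^{1/2}\bigr)^{-n}\,\frac{L(\half,\Pi_M\otimes\tau)}{L(\half,\Pi_M)^{\dim\tau}}\in\C^\times. \]
This is multiplicative in $\tau$, equal to $1$ on the trivial character, and invariant under induction of virtual characters of dimension zero.

\begin{lemma}\label{lem-x}
We have $x_M(\bar\tau)=x_M(\tau)$, and $\sigma(x_M(\tau))=x_M(\sigma\tau)$ for all $\sigma\in\Aut(\C/E)$.
\end{lemma}

\begin{proof}
By Brauer's theorem in dimension zero, we may assume that $\Gamma_M$ is solvable and that $\tau=\psi$ has degree one. By (H1), $\psi$ is trivial at all places above $S$. At the other places $\Pi_M$ is unramified with trivial central character. Therefore
\[ \varepsilon(\half,\Pi_M\otimes\psi)=\varepsilon(\half,\Pi_M)W(\psi)^{2n}=W(\psi)^{2n}. \]
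Since $W(\bar\psi)=W(\psi)^{-1}$, the first claim is the functional equation.

By \cite[Theorem 7.1.2]{GR}, the quotient $L(\half,\Pi_M\otimes\psi)/(\Omega\,\mathcal G(\psi)^n)$ is $\Aut(\C/E)$-equivariant in $\psi$. Here $\mathcal G(\psi)$ is the Gauss sum, and the period $\Omega$ depends only on $\Pi_M$ and on the signature of $\psi$, which is trivial. The numbers $\mathcal G(\psi)/\mathcal G(1)$ and $W(\psi)\Nm\ff(\psi)^{1/2}$ transform in the same way under $\Aut(\C)$. Dividing by the case $\psi=1$ gives the second claim.
\end{proof}

Call a virtual character \emph{orthogonal} if it is a difference of characters of orthogonal representations. For an orthogonal virtual character $\rho$ of $\Gamma_M$, define $\sL_M(\rho)$ by the formula of Theorem \ref{main} over $M$. Since $W(\rho)=1$ by \cite{FQ}, we have
\begin{equation}\label{eq-Lx}
\sL_M(\rho)=x_M(\rho)\,\Nm\ff(\rho)^{n(n+1)/2}\,\delta_\rho^{\,\mu}.
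\end{equation}
By Lemma \ref{lem-x}, this lies in $E(\rho)^\times$. Write $\sim$ for equality up to $(E^\times)^2$. Up to $\sim$, the number $\sL_M(\rho)$ is independent of the choice of $\delta_\rho$ and multiplicative in $\rho$.

Let $M\subset M'$, and let $\rho$ be an orthogonal virtual character of $\Gamma_{M'}$. If $\dim\rho=0$, then $\det\Ind\rho$ is the composite of $\det\rho$ with the transfer, so we may take $\delta_{\Ind\rho}=\mathrm N_{M'/M}(\delta_\rho)$. Hence $\sL_M(\Ind\rho)\sim\sL_{M'}(\rho)$ in this case. In general it follows that
\begin{equation}\label{eq-ind}
\sL_M\bigl(\Ind_{M'}^M\rho\bigr)\sim\sL_{M'}(\rho)\cdot\sL_M\bigl(\Ind_{M'}^M1\bigr)^{\dim\rho},\qquad\sL_M\bigl(\Ind_{M'}^M1\bigr)\in E^\times.
\end{equation}

\subsection{Hyperelementary groups}

A finite group is \emph{$2$-hyperelementary} if it has a cyclic normal subgroup of odd order whose index is a power of $2$. Such a group is supersolvable, its subgroups are $2$-hyperelementary, and the degrees of its irreducible characters are powers of $2$.

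\begin{proposition}\label{prop-hyper}
Suppose that $\Gamma_M$ is $2$-hyperelementary. Then $\sL_M(\rho)$ is a square in $E(\rho)$ for every orthogonal virtual character $\rho$ of $\Gamma_M$.
\end{proposition}

\begin{proof}
We argue by induction on the order of $\Gamma_M$. Put $k:=E(\rho)\subset\R$.

\smallskip
\emph{Step 1: reduction to irreducible characters.} The character $\rho$ is an integral combination of sums over $\Aut(\C/k)$-orbits of characters $\rho'$ of irreducible real representations. By \eqref{eq-Lx} and Lemma \ref{lem-x}, the value of $\sL_M$ on such a sum is, up to $\sim$, the norm of $\sL_M(\rho')$ from $k(\rho')$ to $k$. So we may assume that $\rho$ is irreducible over $\R$.

Suppose that $\rho=\tau+\bar\tau$ with $\tau$ irreducible over $\C$. Then $\det\rho=1$ and $\ff(\rho)=\ff(\tau)^2$, so $\sL_M(\rho)\sim x_M(\tau)^2$. Every $\sigma\in\Aut(\C/k)$ sends $\tau$ to $\tau$ or $\bar\tau$. Hence $x_M(\tau)\in k$ by Lemma \ref{lem-x}, and we are done in this case.

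If $\rho$ is a quadratic character, apply Theorem \ref{thm-dihedral} with $\chi=1$ to $1+\rho$. We are left with the case where $\rho$ is irreducible over $\C$ and $\dim\rho>1$.

\smallskip
\emph{Step 2: the imprimitive case.} Put $G:=\Gamma_M/\ker\rho$, and let $A$ be a maximal abelian normal subgroup of $G$. Since $G$ is supersolvable, $A$ is its own centralizer. Let $\psi$ be a character of $A$ occurring in $\rho$, and let $\Psi$ be its orbit under $\Aut(\C/k)$. All the members of $\Psi$ occur in $\rho$, so they are $G$-conjugate to $\psi$. As $k$ is real, $\Psi$ is stable under inversion.

Let $\Gamma_{M_1}$ be the stabilizer of $\Psi$, and let $\rho_1$ be its representation on the sum of the eigenspaces of the characters in $\Psi$. The translates of $\Psi$ are equal or disjoint, so $\rho=\Ind\rho_1$. The character of $\rho_1$ takes values in $k$. Moreover, $\rho_1$ is orthogonal, since the invariant symmetric form of $\rho$ is non-degenerate on it.

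Suppose that $M_1\neq M$. By induction, $\sL_{M_1}(\rho_1)$ is a square in $k$. The index of $\Gamma_{M_1}$ divides $\dim\rho$, so it is a power of $2$. Hence $\Gamma_{M_1}$ contains the cyclic normal subgroup of odd order, and there is a quadratic extension $M_2$ of $M$ inside $M_1$. By \eqref{eq-ind},
\[ \sL_M\bigl(\Ind_{M_1}^M1\bigr)\sim\sL_{M_2}\bigl(\Ind_{M_1}^{M_2}1\bigr)\cdot\sL_M\bigl(\Ind_{M_2}^M1\bigr)^{[M_1:M_2]}\sim1. \]
Here we used the induction hypothesis and the quadratic case of Step 1. A second application of \eqref{eq-ind} shows that $\sL_M(\rho)$ is a square in $k$.

\smallskip
\emph{Step 3: the primitive case.} Suppose now that $M_1=M$. The characters of $A$ occurring in $\rho$ are then exactly those in $\Psi$. They all have the same kernel, so $\psi$ is faithful. The stabilizer of $\psi$ in $G$ is therefore the centralizer of $A$, which is $A$. It follows that $\rho=\Ind_A^G\psi$. Also, $G/A$ is abelian, since it embeds in the automorphism group of the cyclic group $A$.

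Let $K$ be the extension of $M$ with $\Gal(K/M)=G/A$. As $\dim\rho>1$, we have $\psi\neq\psi^{-1}$, and a unique involution in $G/A$ inverts $\psi$. Let $M'\subset K$ be its fixed field. The representation $\tau:=\Ind_K^{M'}\psi$ is realized on the sum of the eigenlines of $\psi$ and $\psi^{-1}$ in $\rho$. This is a non-degenerate quadratic plane, and the two eigenlines are its isotropic lines. So $\det\tau$ is the quadratic character of $K/M'$. This means that the Hecke character $\chi$ attached to $\psi$ is trivial on $\A_{M'}^\times$.

By (H1), we can complete $(K,\chi)$ to a quadratic datum $\kappa$ over $M'$. Since $\rho=\Ind_{M'}^M\tau$ and $\dim\tau=2$, formula \eqref{eq-ind} and Theorem \ref{thm-dihedral} give
\[ \sL_M(\rho)\sim z(\kappa)^2. \]
Let $\sigma\in\Aut(\C/k)$. The character $\sigma\circ\psi$ is $G$-conjugate to $\psi$, so $\sigma\circ\chi=\chi\circ a^{-1}$ for some $a\in\Gal(K/M)$. Apply Theorem \ref{thm-dihedral}, and then Proposition \ref{prop-descent} to the tower $M\subset M'\subset K$. We obtain $\sigma(z(\kappa))=z(\sigma\kappa)=z(\kappa)$. Thus $z(\kappa)\in k$, which completes the proof.
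\end{proof}

\subsection{Proof of the main results}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
Holomorphy and non-vanishing were shown in Lemma \ref{lem-nonzero}. By the induction theorem of Witt and Berman (\cite[\S12.6, Theorem 28]{Se}), there is an odd integer $m$ such that
\[ m=\sum_i\Ind_{M_i}^F\alpha_i, \]
where each $\Gamma_{M_i}$ is $2$-hyperelementary and each $\alpha_i$ is a virtual representation over $\Q$. Put $\rho_i:=\alpha_i\cdot(\rho|_{\Gamma_{M_i}}-\dim\rho)$. This is an orthogonal virtual character of dimension zero with values in $E(\rho)$, and $m(\rho-\dim\rho)=\sum_i\Ind_{M_i}^F\rho_i$. By \eqref{eq-ind},
\[ \sL(\rho)^m\sim\prod_i\sL_{M_i}(\rho_i). \]
The right hand side is a square in $E(\rho)$ by Proposition \ref{prop-hyper}. Since $\sL(\rho)\in E(\rho)^\times$ and $m$ is odd, $\sL(\rho)$ is a square in $E(\rho)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
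Take $S$ to consist of $\infty$ and the primes dividing the level. By \cite[Theorem 1.1]{CNT}, every symmetric power of $f$ has a cuspidal base change to every totally real field. We have $\wedge^2\Sym^{2n-1}=\bigoplus_{j=0}^{n-1}\Sym^{4j}$, and the $L$-functions of the summands with $j>0$ are finite and non-zero at $s=1$. So the base changes of $\Pi$ are of symplectic type, and (H2) holds.

We have $\Q(\Pi)\subset\Q(f)$ and $\mu_i=(k-2)(2n+1-2i)/2$, so that $|\mu|=(k-2)n^2/2$. Since $\det\rho$ is even, we may take $\delta_\rho=\ff(\det\rho)$. By a theorem of Serre (\cite{Se2}), $\ff(\rho)/\ff(\det\rho)$ is a square. The corollary now follows from Theorem \ref{main}.
\end{proof}

\end{document}
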